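\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Amb}{\mathbb A}
\newcommand{\Eu}{\mathsf E}
\newcommand{\V}{\mathcal V}
\newcommand{\Lag}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\operatorname{av}(#1)}

\title[Zermelo navigation and positive flag curvature]
      {Zermelo navigation and positive flag curvature on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a product of $N$ compact rank one symmetric spaces, each of them
$(N-1)$-connected, admits a smooth strongly convex Finsler metric of positive
flag curvature. This covers every product of two simply connected spheres or
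projective spaces, as well as symmetric spaces of arbitrarily large rank. The
metrics come from a form of Zermelo navigation in which the wind on one factor
is controlled by the motion on the others.
\end{abstract}

\maketitle

%-----------------------------------------------------------------------------

\section{Introduction}

\subsection{Purpose}

Bao, Robles and Shen \cite{BRS04} used Zermelo navigation to classify the
Randers metrics of constant flag curvature. In positive curvature the answer
is a round sphere under a Killing wind, which recovers Katok's examples
\cite{K73}. Thus navigation produces new positively curved metrics on a
familiar manifold. Our purpose is to use it to produce new positively curved
{\it manifolds}.

Products are the classical test case, because of Hopf's conjectures. Brendle
and Hung \cite{BH26} recently found a Riemannian metric of positive sectional
curvature on $S^2\times S^2$; see also \cite{FW26}. Several other products of
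two spheres have followed, among them $S^2\times S^3$, $S^3\times S^3$ and
$S^7\times S^7$ \cite{GFL26a,GFL26b,LP26}. Work on the Finsler problem has
concentrated on homogeneous metrics \cite{DX16}, and a symmetric space of rank
greater than one has no invariant metric of positive flag curvature
\cite{XZ16}. A Killing wind alone cannot help, since it preserves the set of
flag curvatures \cite{HM15,FM17}. It does lead to the weaker property that
every plane contains {\it some} flagpole of positive curvature. Xu and Deng
\cite{XD16} obtained that property on $S^2\times S^3$, $S^3\times S^3$ and
$S^6\times S^7$; see also \cite{X16}.

Our main result is Theorem \ref{main} in \S\ref{s:main}:
\begin{quote}
{\it If $N\geqslant2$ and $Y_1,\dots,Y_N$ are $(N-1)$-connected compact rank
one symmetric spaces, then $Y_1\times\cdots\times Y_N$ admits a smooth
strongly convex Finsler metric all of whose flag curvatures are positive.}
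\end{quote}
As in \cite{BRS04}, Finsler metrics are not required to be reversible. We draw
attention to three consequences.
\begin{itemize}
\item The Finsler form of Hopf's product problem is settled for all pairs of
      simply connected compact rank one symmetric spaces. In particular this
      includes $S^p\times S^q$ for all $p,q\geqslant2$.
\item There is no bound on the number of factors. We know of no earlier
      positively curved metric, Riemannian or Finslerian, on a product of
      three or more closed manifolds of positive dimension.
\item In dimension $n$, the total Betti number of a positively curved Finsler
      manifold can be as large as $2^{\lfloor\sqrt n\rfloor}$.
\end{itemize}

\subsection{Summary of contents}

Section \ref{s:form} expresses flag curvature through a quadratic form $Q$
which makes sense for every Hamiltonian and is additive over products. The
underlying idea, that curvature is an invariant of a curve of Lagrangian
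subspaces, is well established \cite{F86,AG97,AD09}, and its behavior under
reduction is studied in \cite{ACZ05}.

Section \ref{s:rankone} isolates the source of positivity. A wind whose
strength oscillates in step with a great circle of one factor transfers some
of that factor's curvature to a flat direction. The effect vanishes on certain
great circles, and we repair this by averaging along a Killing wind.

In \S\ref{s:one} we build a non-homogeneous Hamiltonian on each factor. Its
curvature is positive in all directions when the momentum is large, and on a
hyperplane of directions everywhere. In \S\ref{s:assemble} these Hamiltonians
are added. On a high energy level at least one factor has large momentum, and
it supplies the missing direction to each of the others. The theorem and its
consequences are collected in \S\ref{s:main}, and an Appendix contains the
required facts about torus actions.

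A factor can supply $d$ directions, where $d$ is listed below. This accounts
for our hypothesis $d\geqslant N-1$.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
factor & $S^n$ & $\mathbb CP^n$ & $\mathbb HP^n$ & $\mathbb OP^2$\\
\hline
connectivity $d$ & $n-1$ & $1$ & $3$ & $7$\\
\hline
allowed in products of $N$ factors for & $N\leqslant n$ & $N=2$
 & $N\leqslant4$ & $N\leqslant8$\\
\hline
\end{tabular}
\end{center}

%-----------------------------------------------------------------------------

\section{Flag curvature as a quadratic form}\label{s:form}

On a cotangent bundle, let $\omega=\sum dx^i\wedge dp_i$, and define $X_H$ by
$\omega(X_H,\cdot)=dH$. We write $\V$ for the vertical distribution and
$\Eu=\sum p_i\,\partial_{p_i}$ for the Euler field. A vector field $W$ on the
base is identified with the function $p\mapsto p(W)$. Homogeneity always
refers to positive dilations of the fibers, and the degree is $1$ unless
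stated otherwise. The letters $c$, $C$ denote positive constants.

\subsection{The form $Q$}

Let $H$ be a Hamiltonian, possibly time dependent, with flow $\phi_t$. For a
vector field $e(t)$ along a trajectory, put
$De:=d\phi_t\,\frac{d}{dt}(d\phi_t^{-1}e)$. Then
$\frac d{dt}\omega(e,e')=\omega(De,e')+\omega(e,De')$. If $H$ is autonomous
and $e$ is the restriction of a vector field, then $De=[X_H,e]$. Define
\[
 Q(e)=Q^H(e):=\tfrac32\,\omega(De,D^2e)+\tfrac12\,\omega(e,D^3e).
\]
The Leibniz rule gives
\begin{equation}\label{polar}
 Q(e+e')=Q(e)+Q(e')+3\omega(De',D^2e)+\omega(e',D^3e)
          +\tfrac12\tfrac{d^3}{dt^3}\,\omega(e,e').
\end{equation}

Suppose that $e$, $e'$ are sections of a Lagrangian distribution $\Lag$. The
last term then vanishes. So the polarization of $Q$ depends only on the
$1$-jet of $e'$ and, by symmetry, only on that of $e$. Hence $Q$ is a
quadratic form on $1$-jets of sections of $\Lag$. At $t=0$,
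\begin{equation}\label{jet}
 Q(e+te')=Q(e)+3\omega(e',D^2e)+3\omega(e',De').
\end{equation}
We write $\|e\|$ for the norm of the $1$-jet at $t=0$, computed in a local
frame.

If $\Phi$ is symplectic, the form of $H\circ\Phi$ on $\V$ corresponds to the
form of $H$ on $d\Phi(\V)$. This allows us to perturb the distribution in
place of the Hamiltonian.

\subsection{A criterion for positive flag curvature}

If $H$ is homogeneous, then $D\Eu=0$. When $\Eu$ lies in $\Lag$, we have
$\omega(e',\Eu)=\omega(De',\Eu)=0$ for all sections $e'$. By \eqref{polar},
$Q$ descends to $1$-jets of sections of $\Lag/\R\Eu$.

\begin{lemma}\label{criterion}
Let $H$ be smooth, positive and homogeneous on $T^*M\setminus0$. If $Q^H$ is
positive definite on $1$-jets of sections of $\V/\R\Eu$, then $H$ is the dual
norm of a strongly convex Finsler metric with positive flag curvature.
\end{lemma}

{\it Proof}: For vertical $e'$, the number $\omega(e',De')$ is the fiber
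Hessian of $H$ evaluated on $e'$. By \eqref{jet} this Hessian is positive
modulo $\Eu$. So $H^2$ is strongly convex, and its Legendre transform defines
a strongly convex Finsler metric.

On $\{H=1\}$, the flow of $H$ is the geodesic flow. Along a geodesic, use a
parallel normal frame which is orthonormal for the fundamental tensor. The
contact distribution consists of the pairs $(q,y)$ formed by the value and the
derivative of a normal Jacobi field. There
$\omega((q,y),(\tilde q,\tilde y))=q\cdot\tilde y-y\cdot\tilde q$, and the
Jacobi equation \cite{BCS00} gives $D(q,y)=(\dot q-y,\ \dot y+Rq)$. Sections
of $\V/\R\Eu$ are represented by $e=(0,y)$, and substitution yields
\[
 Q(e)=3|\dot y|^2+y\cdot Ry .
\]
The flag curvatures are the numbers $y\cdot Ry/|y|^2$. \qed

\subsection{First integrals and changes of time}

The next formulas hold for arbitrary vector fields along a trajectory.

\begin{lemma}\label{shear}
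{\rm(a)} Let $I=(I_1,\dots,I_k)$ be Poisson commuting functions and let
$H=F(t,I)$. Along a given trajectory, let $H^0=\sum F_a(t)I_a$ be the
linearization of $H$ in $I$, let $F''(t)$ be the Hessian of $F$ in $I$, and
put $n=dI(e)$. Then
\begin{align*}
 Q^H(e)&=Q^{H^0}(e)+3F''(\dot n,\dot n)+3\dot F''(n,\dot n)
         +\tfrac12\ddot F''(n,n),\\
 \omega(e,De)&=\omega(e,D^0e)+F''(n,n).
\end{align*}
{\rm(b)} If $H$ is autonomous, with operator $D$, and $\vt(t)>0$, then
\[
 Q^{\vt H}(e)=\vt^3Q^H(e)+\tfrac32\vt\dot\vt\,\omega(e,D^2e)
              +\tfrac12\ddot\vt\,\omega(e,De).
\]
\end{lemma}

{\it Proof}: We have $De=D^0e-\sum (F''n)_aX_{I_a}$, which gives the second
formula in (a). The pull-back of $e$ by the flow of $H$ is its pull-back by
the flow of $H^0$ plus $\sum k_aX_{I_a}$, where $k=-(\int_0^tF'')\,n$. Since
$\omega(X_{I_a},X_{I_b})=0$ and $\omega(X_{I_a},e)=n_a$, this changes $Q$ at
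$t=0$ by
$\frac32(\dot k\cdot\ddot n-\ddot k\cdot\dot n)-\frac12\dddot k\cdot n$.
Expanding gives the first formula. Part (b) is the chain rule. \qed

\medskip
Note that $\omega(e,D^2e)$ is the time derivative of $\omega(e,De)$.

\subsection{Winds controlled by a second system}\label{s:wind}

In terms of dual norms, Zermelo navigation under a wind $W$ replaces $H$ by
$H+W$. We shall let the strength of the wind depend on the state of another
system, and implement it by a symplectic map.

Let $P$ be an open subset of a cotangent bundle. Let $W_1,\dots,W_k$ be
commuting vector fields on a manifold $Y'$, and let
$\lambda=(W_1,\dots,W_k):T^*Y'\to\R^k$. Consider a Hamiltonian on
$P\times T^*Y'$ of the form
\[
 v=\eps\,\alpha_\lambda+\tfrac12\eps^2\beta_\lambda+v' .
\]
Here $\alpha_m$ and $\beta_m$ are functions on $P$ which depend linearly and
quadratically, respectively, on $m\in\R^k$. The term $v'$ is a function on
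$P$ depending affinely on $\lambda$, with $v'=O(\eps)$ and
$\partial_\lambda v'=O(\eps^2)$. The symbol $O(\eps^j)$ stands for $\eps^j$
times an expression that is smooth in all variables, including $\eps$. In
particular, it may be differentiated.

\begin{lemma}\label{wind}
Let $\Phi$ be the time one flow of $v$. Over a compact set and for small
$\eps>0$, the distribution $d\Phi(\V)$ is parametrized linearly by pairs
$(e,w)$ of vertical vectors on $P$ and $T^*Y'$, through
\[
 \Big(\eps\,(e+X_{\alpha_m})+O(\eps^2),\ \
      w+\eps^2\textstyle\sum_j\zeta_jX_{W_j}\Big),
 \qquad m:=d\lambda(w).
\]
Up to $O(\eps)$, the vector $\zeta$ is linear in $(e,m)$ with coefficients
which are functions on $P$, and
$m\cdot\zeta=d\alpha_m(e)+\beta_m+O(\eps)$.
\end{lemma}

{\it Proof}: The flow conserves $\lambda$. On $P$ it is the flow of $v$ with
$\lambda$ held fixed. On $T^*Y'$ it applies the cotangent lift of
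$\exp(\sum z_jW_j)$, where $z=\int_0^1\partial_\lambda v\,ds$. Such a lift
preserves $\V$ and $\lambda$. Vary the initial point vertically, by $\eps e$
in $P$ and by the preimage of $w$ in $T^*Y'$. At time $s$, the variation in
$P$ is $\eps(e+sX_{\alpha_m})+O(\eps^2)$. So the variation of $z$ is
$\eps^2\zeta$, with $\zeta$ of the stated form and
\[
 m\cdot\zeta=\int_0^1\big(d\alpha_m(e+sX_{\alpha_m})+\beta_m\big)\,ds+O(\eps).
\]
Finally, $d\alpha_m(X_{\alpha_m})=0$. \qed

%-----------------------------------------------------------------------------

\section{Navigation on rank one symmetric spaces}\label{s:rankone}

\subsection{The standard models}

Let $Y$ be a simply connected compact rank one symmetric space with maximal
sectional curvature $1$. We identify vectors with covectors and put $r=|p|$.
For $p\ne0$, the Jacobi operator $R=R(\cdot,p/r)\,p/r$ on $p^\perp$ has the
eigenvalue $1$ on a subspace $B_p$, and the eigenvalue $\frac14$ on the
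orthogonal complement. The dimension of $B_p$ is the number $d$ in the table
of \S1.2.

We use the standard equivariant isometric embedding of $Y$ into a Euclidean
space $\Amb$; see \cite{B78,T68}.
\begin{itemize}
\item For $S^n$, take $\Amb=\R^{n+1}$. The subspace $B_p\subset\Amb$ is
      constant along each geodesic.
\item For a projective space, take the traceless parts of the Hermitian
      projections of rank one. Every geodesic is a great circle in a
      projective line, which is a round $(d+1)$-sphere in an affine subspace
      of $\Amb$. The space $B_p$ is tangent to this sphere, and is again
      constant along the geodesic.
\end{itemize}
In the second case, a parallel field $\xi$ normal to the projective line is
tangent to a totally geodesic real projective plane. There the geodesic is
$uu^t$ with $u=\cos(t/2)u_1+\sin(t/2)u_2$, and $\xi$ is a multiple of
$uu_3^t+u_3u^t$. Thus $\ddot\xi=-\frac14\xi$ in $\Amb$.

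For $f\in\Amb$, write its projection to $p^\perp\subset T_xY$ as $b_f+J_f$,
where $b_f\in B_p$ and $J_f\perp B_p$. We have just seen that, along each
geodesic, $b_f$ {\it is parallel and $J_f$ is a Jacobi field}.

\subsection{The basic computation}

Split tangent vectors of $T^*Y$ into horizontal and vertical parts $(q,y)$.
For $q,y\perp p$, the operator of the Hamiltonian $r$ is
$D_r(q,y)=(q'-y/r,\ y'+rRq)$, where the prime is the covariant derivative.
Put
\[
 \alpha_f:=\frac{\langle f,p\rangle}{r},\qquad
 \sigma_f:=\Big(\frac{b_f+J_f}{r},\ J_f'\Big).
\]
Then $\sigma_f-X_{\alpha_f}$ is vertical and $dr(\sigma_f)=0$. At $r=1$,
\[
 D_r\sigma_f=(0,b_f),\qquad D_r^2\sigma_f=(-b_f,0),\qquad
 D_r^3\sigma_f=(0,-b_f).
\]
For a section $e=(0,y)$ with $y\perp p$, it follows that
\begin{equation}\label{gain}
\begin{split}
 Q^r(e)&+\eps\big[3\omega(D_re,D_r^2\sigma_f)+\omega(e,D_r^3\sigma_f)\big]
        +\eps^2Q^r(\sigma_f)\\
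 &=3|y'|^2+\langle Ry,y\rangle+3\eps\langle y',b_f\rangle+\eps^2|b_f|^2\\
 &\geqslant\tfrac37|y'|^2+\tfrac14|y|^2+\tfrac18\eps^2|b_f|^2 .
\end{split}
\end{equation}
The last term will become the curvature of a previously flat direction.

\subsection{Averaging along a Killing wind}\label{s:average}

Let $\mathbb T$ be a maximal torus in the isometry group of $Y$, and let
$\operatorname{av}$ denote the average of a function on $T^*Y$ over
$\mathbb T$. The following is proved in the Appendix.

\begin{lemma}\label{generic}
There exist a $d$-dimensional subspace of $\Amb$, henceforth denoted by
$\R^d$, and a Killing field $W$, such that $\av{|b_f|^2}>0$ and $\av{W^2}>0$
at every $p\ne0$, for every nonzero $f\in\R^d$.
\end{lemma}

Fix a Killing field $Z$ whose flow is dense in $\mathbb T$, and write
$\partial$ for differentiation along $X_Z$. The functions $|b_f|^2$ span a
finite dimensional $\mathbb T$-invariant space, and so do the products of two
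Killing fields. Both spaces consist of first integrals of $r$. In each of
them, $\partial$ is invertible on the functions of average zero. Hence there
are first integrals $P_f$ and $U$ of $r$ with
\begin{equation}\label{correctors}
 \partial^3P_f=\av{|b_f|^2}-|b_f|^2,\qquad \partial^3U=\av{W^2}-W^2 .
\end{equation}
Here $P_f$ is quadratic in $f$ and homogeneous of degree $0$ in $p$, while
$U$ is a quadratic form in $p$.

The flow of $Z$ preserves $\V$ and commutes with that of any function $h(r)$.
Therefore $h(r)+\kappa Z$ and $h(r)$ have the same form $Q$ on $\V$, for any
constant $\kappa$, once sections are carried along by that flow. This is the
invariance of flag curvature under Killing winds \cite{BRS04,HM15,FM17}.

%-----------------------------------------------------------------------------

\section{A Hamiltonian for one factor}\label{s:one}

\subsection{The construction}

We work on $T^*Y\times T^*\R^d$, and denote the momentum on the second factor
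by $\ell$. Everything will be invariant under translations of $\R^d$. Fix
$\ell_0\ne0$, and put $\tau=\tau(\ell):=\langle\ell,\ell_0\rangle/|\ell_0|^2$.
Our functions need only be defined near the cone
\[
 \Gamma:=\{\ell=\tau\ell_0,\ \tau\geqslant0,\ (p,\ell)\ne0\},
\]
which is compact modulo dilations and translations. Choose smooth functions
as follows.
\begin{itemize}
\item $k_0(r,\tau)$ is convex and homogeneous. It equals $3\tau$ for
      $r\leqslant2\tau$, and $r$ for $r\geqslant4\tau$.
\item $\psi(s)$ is convex. It equals $s^2$ for $s\leqslant5$, and is affine
      for $s\geqslant6$.
\item $\chi(s)$ equals $0$ for $s\leqslant\frac12$, and $1$ for
      $s\geqslant1$.
\end{itemize}
There are three parameters, to be chosen in this order: $\Lambda$ large, $g$
small, and $\delta$ small. Set $\eps^2=g\delta^3$, and define
\begin{align*}
 K_0&:=k+\delta Z,\qquad k:=k_0(r,\tau)+\delta\sqrt{r^2+|\ell|^2},\\
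 \varphi&:=\Lambda\,\tau\,\psi(r/\tau)\,\frac{U}{r^2}
           +\chi(r/\tau)\,\frac{P_\ell}{8r},\\
 v&:=\chi(r/\tau)\big(\eps\,\alpha_\ell
           -\tfrac12\eps^2\,d\alpha_\ell(\sigma_\ell)\big).
\end{align*}
These are homogeneous in $(p,\ell)$. They are smooth at $p=0$ and extend
smoothly across $\tau=0$. Let $\Psi$ be the time $-g$ flow of $\varphi$, and
$\Phi$ the time one flow of $v$. Put
\[
 K:=K_0\circ\Psi\circ\Phi,\qquad S:=K(\,\cdot\,;\ell_0):T^*Y\to\R .
\]
The map $\Psi$ preserves $r$ and $\ell$. So $K_0\circ\Psi=k+\delta Z_g$, where
\[
 Z_g:=Z\circ\Psi=Z+g\,\partial\varphi+O(g^2)
\]
commutes with $r$ and $\ell$. We shall study $k+\delta Z_g$ on the
distribution $\Lag:=d\Phi(\V)$, and prove two assertions.
\begin{itemize}
\item[(A)] At every point of $T^*Y$, $Q^S(e)>0$ for every vertical section
           with nonzero $1$-jet such that $dW(e)=0$ at that point.
\item[(B)] At the points of $\Gamma$ with $r\geqslant6\tau$, the form of
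           $k+\delta Z_g$ is positive definite on $1$-jets of $\Lag/\R\Eu$.
\end{itemize}
Observe that $Q^S$ is the restriction of $Q^K$ to sections with $d\ell=0$.

\subsection{Small momenta}\label{s:small}

Let $\ell=\ell_0$ and $r\leqslant2$. Up to an additive constant, our
Hamiltonian is $\delta(h+Z_g)$, with $h=\sqrt{r^2+|\ell_0|^2}$. As
$\delta\to0$, the map $\Phi$ tends smoothly to the identity. To prove (A) in
this region, it is therefore enough to show that
\begin{equation}\label{small}
 Q^{h+Z_g}(e)+g\Lambda\,dW(e)^2
\end{equation}
is positive definite on $1$-jets of $\V$ for small $g>0$.

The operator of $h$ is $(q,y)\mapsto(q'-Ay,\ y'+Bq)$. Here $A>0$ is the fiber
Hessian, and $B=rh'(r)R\geqslant0$ (with $B=0$ at $p=0$). Both are parallel.
Thus $Q^h=3\langle Ay',y'\rangle+\langle BAy,Ay\rangle$, and \eqref{small} is
nonnegative at $g=0$. Where $p\ne0$, its kernel is spanned by the jet of the
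radial field $e=\partial_r$. At $p=0$, the kernel consists of the multiples of
limits of such jets.

We compute the $g$-derivative at $g=0$ on this kernel. Let $D$ belong to
$h+Z$, and let $D_\varphi$ be the Lie derivative along $X_\varphi$. Then
$De=-h''X_r$ and $D^2e=0$. The $g$-derivative of $D^j$ is
$D^jD_\varphi-D_\varphi D^j$. So that of $Q(e)$ is
\[
 \tfrac32\omega(De,D^2D_\varphi e)+\tfrac12\omega(e,D^3D_\varphi e)
 =\tfrac12\tfrac{d^3}{dt^3}\,\omega(e,D_\varphi e)
 =\tfrac12\partial^3\varphi_{rr}.
\]
(The jet of $e$ varies with $g$, but this has no first order effect at an
element of the kernel.) By \eqref{correctors}, the derivative of \eqref{small}
is at least $\Lambda\av{W^2}/r^2-C$, with $C$ independent of $\Lambda$. For
large $\Lambda$ this is uniformly positive, and by continuity the same holds
at $p=0$. Compactness now shows that \eqref{small} is positive definite for
small $g>0$.

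\subsection{Large momenta}

Let $r\geqslant2\tau$. By homogeneity we may take $r=1$ and
$0\leqslant\tau\leqslant\frac12$. In a neighborhood of this set, $\chi=1$.

\subsubsection{Normalization}

Put $\vt=\partial k/\partial r$ and $\kappa=\delta/\vt$. Then
$c\delta\leqslant\vt\leqslant2$, and so
\[
 0<\kappa\leqslant C,\qquad \eps^2=g\vt^3\kappa^3\leqslant8g\kappa^3 .
\]
Represent sections of $\Lag/\R\Eu$ by sections $u$ of $\Lag\cap\ker dr$. From
now on in this subsection, $t$, $D$ and $Q$ refer to the Hamiltonian
$r+\kappa Z_g$, with $\kappa$ held fixed. The Hessian of $k$ in $\ell$ is at
least $c\delta$. By Lemma \ref{shear}, the form of $k+\delta Z_g$ is thus at
least $\vt^3$ times
\begin{equation}\label{target}
 Q(u)+c\kappa\,\big|\tfrac d{dt}\,d\ell(u)\big|^2 .
\end{equation}

For $m\in\R^d$, let $\partial_m$ be the constant vertical field with
$d\ell(\partial_m)=m$. By Lemma \ref{wind}, $\Lag\cap\ker dr$ is locally
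spanned by fields $(0,y)+O(\eps)$ with $y\perp p$ and $d\ell=0$, together
with fields
\[
 w_m=\partial_m+\eps\sigma_m+\eps^2\rho_m,\qquad
 d\ell(\rho_m)=0,\qquad \omega(\partial_m,\rho_m)=O(\eps).
\]
For the latter, take $e=\sigma_m-X_{\alpha_m}+O(\eps)$ in that lemma. The
second term of $v$ was chosen to make $m\cdot\zeta=O(\eps)$.

Every $1$-jet is now represented by a section
\[
 u=\tilde e+w_m+t\,w_{m'},
\]
where $\tilde e=e+O(\eps)$, and $e=(0,y)$ has coefficients affine in $t$. We
measure it by
\[
 n^2:=\|e\|^2+g\kappa^3|m|^2+\kappa|m'|^2 .
\]

\subsubsection{Expansion of $Q$}

As an operator on vector fields, $D=D_r+\kappa D_g$, where $D_g$ is the Lie
derivative along $X_{Z_g}$. The two summands commute. Also $D_r\partial_m=0$
and $D_g\partial_m=O(g)$. Therefore
\begin{equation}\label{slowfield}
 D^j\partial_m=\kappa^jD_g^j\partial_m=O(g\kappa^j)\,|m|,\qquad j\geqslant1 .
\end{equation}
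Let $D_\circ$ and $Q_\circ$ belong to $r+\kappa Z$. They do not involve
$\Lambda$, although the error terms below do. We treat the terms of $Q(u)$ in
turn.
\begin{itemize}
\item First, $Q(\tilde e)=Q_\circ(e)+O(g+\eps)\|e\|^2$. By \S\ref{s:average},
      $Q_\circ(e)\geqslant c\|e\|^2$.
\item By \eqref{polar} and \eqref{slowfield}, the cross term between
      $\tilde e$ and $w_m$ is
      \[
       \eps\big[3\omega(D_\circ e,D_\circ^2\sigma_m)
                +\omega(e,D_\circ^3\sigma_m)\big]
       +O(g\kappa^2+g\eps+\eps^2)\,\|e\|\,|m| .
      \]
\item The function $\omega(\partial_m,D_g\partial_m)$ is the second derivative
      $(Z_g)_{mm}=g\,\partial\varphi_{mm}+O(g^2)|m|^2$. Differentiating it
      twice along $X_{Z_g}$ gives
      \[
       Q(\partial_m)=\tfrac12g\kappa^3\partial^3\varphi_{mm}
                     +O(g^2\kappa^3)|m|^2 .
      \]
      Apply \eqref{polar} to $\partial_m$ and $\eps\sigma_m+\eps^2\rho_m$,
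      whose $\omega$-product is $O(\eps^3)|m|^2$. We get
      \[
       Q(w_m)=Q(\partial_m)+\eps^2Q_\circ(\sigma_m)
              +O(\eps g\kappa^2+g\eps^2+\eps^3)|m|^2 .
      \]
\item The terms containing $m'$ are given by \eqref{jet}. We have
      $\omega(w_{m'},\tilde e)=0$ and $\omega(\partial_{m'},\sigma_m)=0$.
      Differentiating these twice and using \eqref{slowfield} yields the first
      two estimates below, and the third is immediate:
      \begin{align*}
       \omega(w_{m'},D^2\tilde e)&=O(g\kappa+\eps)\,|m'|\,\|e\|,\\
       \omega(w_{m'},D^2w_m)&=O(g\kappa^2+\eps g\kappa+\eps^2)\,|m'|\,|m|,\\
       \omega(w_{m'},Dw_{m'})&=O(g\kappa+\eps)\,|m'|^2 .
      \end{align*}
\end{itemize}
Since $\eps^2\leqslant8g\kappa^3$, each error term is $O(\sqrt g)\,n^2$,
uniformly in $\delta$. So \eqref{target} is at least
\begin{equation}\label{expansion}
 G+\tfrac12g\kappa^3\partial^3\varphi_{mm}+c\kappa|m'|^2
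  -C_\Lambda\sqrt g\,n^2,
\end{equation}
where
\[
 G:=Q_\circ(e)+\eps\big[3\omega(D_\circ e,D_\circ^2\sigma_m)
       +\omega(e,D_\circ^3\sigma_m)\big]+\eps^2Q_\circ(\sigma_m).
\]
By \eqref{correctors},
\begin{equation}\label{phimm}
 \tfrac12\partial^3\varphi_{mm}
 =\frac{\Lambda\psi''(1/\tau)}{2\tau^3}\,\tau(m)^2\big(\av{W^2}-W^2\big)
  +\tfrac18\big(\av{|b_m|^2}-|b_m|^2\big).
\end{equation}
The first term on the right is absent when $\tau\leqslant\frac16$.

\subsubsection{Proof of {\rm(A)} and {\rm(B)}}

When $\tau\geqslant\frac16$, only the sections occurring in (A) need to be
considered. They have the form $u+s\Eu$, and are annihilated by $d\ell$ and, at
$t=0$, by $d(W\circ\Phi^{-1})$. The first condition says that
$m=-s\tau\ell_0$. The second then gives
$|W|\,|m|\leqslant C(\|e\|+\eps|m|)\leqslant Cn$. So the term $-W^2$ in
\eqref{phimm} contributes $O(g)n^2$ to \eqref{expansion}, and can be absorbed
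into the error. Two ranges remain.
\begin{itemize}
\item Let $\frac14\leqslant\tau\leqslant\frac12$. Then $\psi''(1/\tau)=2$, and
      $m$ is a multiple of $\ell_0$. Also
      $G\geqslant c\|e\|^2-Cg\kappa^3|m|^2$. Hence \eqref{expansion} is at
      least
      \[
       c\|e\|^2+(c\Lambda-C)g\kappa^3|m|^2+c\kappa|m'|^2
       -C_\Lambda\sqrt g\,n^2,
      \]
      with $c$ and $C$ independent of $\Lambda$.
\item Let $0\leqslant\tau\leqslant\frac14$. Then $\vt=1+O(\delta)$, so
      $\kappa=O(\delta)$ and $\eps^2=g\kappa^3(1+O(\delta))$. Up to
      $O(\delta)n^2$, the quantity $G$ is the left side of \eqref{gain}. The
      term $\frac18\eps^2|b_m|^2$ there cancels the last term of
      \eqref{phimm}. Hence \eqref{expansion} is at least
      \[
       c\|e\|^2+\tfrac18g\kappa^3\av{|b_m|^2}+c\kappa|m'|^2
       -C_\Lambda(\sqrt g+\delta)\,n^2 .
      \]
\end{itemize}
Choose $\Lambda$ large, then $g$ small, then $\delta$ small, respecting also
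the requirements of \S\ref{s:small}. By Lemma \ref{generic}, both expressions
are at least $cn^2$. This proves (A) and (B). The three parameters are now
fixed, and we are free to reuse their names later.

\subsection{Behavior at infinity}\label{s:infinity}

Assertion (B) includes positivity in the directions $\partial_m$. We need to
record this in terms of $T^*Y$ alone.

\subsubsection{The extended form}

Let $a_m$ and $\beta_m$ be functions on $T^*Y$, respectively linear and
quadratic in $m$. Given a Hamiltonian on $T^*Y$, a vertical section $e$ and a
constant vector $m$, put
\begin{gather*}
 \bar e:=e+X_{a_m},\qquad \eta:=da_m(e)+\beta_m,\\
 \widehat Q(e,m):=Q(\bar e)-\tfrac12\dddot\eta,\qquad
 \varpi(e,m):=\omega(\bar e,D\bar e)-\dot\eta .
\end{gather*}
By \eqref{polar}, $\widehat Q$ is a quadratic form in $m$ and the $1$-jet of
$e$. Moreover, $\widehat Q$ and $\varpi$ are the values of $Q$ and
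$\omega(\cdot,D\,\cdot)$ on the field $(\bar e;\eta,1)$ of $T^*Y\times T^*\R$,
for the Hamiltonian pulled back from $T^*Y$. So Lemma \ref{shear} applies to
them.

\subsubsection{The choice of $a$ and $\beta$}

The map $\Theta=\Psi\circ\Phi$ commutes with translations of $\R^d$ and
preserves $\ell$. At $\ell=\ell_0$ it induces a symplectic map $\Theta_0$ of
$T^*Y$. There, $\Theta':=(\Theta_0^{-1}\times\mathrm{id})\circ\Theta$ fixes
the point of $T^*Y$, and translates the position in $\R^d$ by some function
$a:T^*Y\to\R^d$. Put $a_m=m\cdot a$. Since $\Theta'$ is symplectic,
\[
 d\Theta'(e+\partial_m)=\big(e+X_{a_m};\ da(e)+\mathsf Bm,\ m\big)
\]
for some matrix function $\mathsf B$. Put $\beta_m=m\cdot\mathsf Bm$. Then
$\widehat Q$ and $\varpi$, for the Hamiltonian $S$, are the values of $Q$ and
$\omega(\cdot,D\,\cdot)$ on $u:=d\Theta(e+\partial_m)$, for the Hamiltonian
$S_0:=K_0(\,\cdot\,;\ell_0)$.

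Let $\mathcal C\subset\R^d$ be a finite nonempty union of linear subspaces,
none of which contains $\ell_0$. Call $(e,m)$ {\it admissible} if either
$m\in\mathcal C$, or $dS(\bar e)=0$ at $t=0$.

\subsubsection{A uniform estimate}

Compare $S_0$ with $K_0$ by Lemma \ref{shear}(a), using $I=(r,Z,\ell)$. Since
$m$ is constant, they give the same value of $Q(u)$. Their values of
$\omega(u,Du)$ differ by
\[
 \Delta:=2s\,k_{r\ell}(m)+k_{\ell\ell}(m,m),\qquad s:=dr(u).
\]
All these quantities scale in the same way under dilations. Where $S$ is
large, we may therefore dilate to $r=1$, $\ell=\tau\ell_0$, with $\tau>0$
small. There $k_{r\ell}=O(\tau)$.

Write $u=u^\circ+s\Eu$, so that $d\ell(u^\circ)=m-s\tau\ell_0$. By (B),
transported by $\Psi$, we have $Q(u)\geqslant c\|u^\circ\|^2$. For the
homogeneous Hamiltonian $K_0$, the function $\omega(u,Du)$ equals
$\omega(u^\circ,Du^\circ)$, so it and its time derivative are bounded by
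$C\|u^\circ\|^2$. Also $\tau|\dot s|\leqslant C\|u^\circ\|$, because $m$ is
constant. For admissible pairs we have in addition
\[
 |m|+\tau|s|\leqslant C\|u^\circ\| .
\]
If $m\in\mathcal C$, this holds because $m$ makes a definite angle with
$\pm\ell_0$. If $dS(\bar e)=0$, then
$dS_0(u^\circ)+s\,(k_r+\delta Z)=0$, and $k_r+\delta Z\geqslant\frac12$; so
even $|s|\leqslant C\|u^\circ\|$.

It follows that $|\Delta|+|\dot\Delta|\leqslant CQ(u)$, and that $Q(u)=0$ only
when $m$ and the $1$-jet of $e$ vanish.

\subsection{Summary}

\begin{proposition}\label{factor}
Given $\ell_0$ and $\mathcal C$, there exist a vector field $W$ on $Y$ and
smooth functions $S$, $a_m$, $\beta_m$ on $T^*Y$ with these properties.
\begin{itemize}
\item[(1)] $S$ is proper and bounded below. The function $\Eu S-S$ and its
           first two derivatives along $X_S$ are bounded.
\item[(2)] For some constant $C_1$, the form $Q^S(e)+C_1\,dW(e)^2$ is positive
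           definite on $1$-jets of $\V$ over $\{S\leqslant0\}$.
\item[(3)] Over $\{S\geqslant0\}$, every admissible pair with
           $\|e\|+|m|\ne0$ satisfies $\widehat Q>0$ and
           $|\varpi|+|\dot\varpi|\leqslant C\widehat Q$. In particular, $Q^S$
           is positive definite there.
\end{itemize}
\end{proposition}

{\it Proof}: The function $S$ is proper and bounded below because $K>0$ at
$\ell=0$. By Euler's identity, $\Eu S-S=-\ell_0\cdot\partial_\ell K$. This
function and its derivatives along $X_K$ are smooth on $\Gamma$ and
homogeneous of degree $0$, hence bounded. Subtract a large constant from $S$,
which does not affect (1). Then (3) is the content of \S\ref{s:infinity}, and
(2) follows from (A) by compactness. \qed

%-----------------------------------------------------------------------------

\section{Assembling the factors}\label{s:assemble}

Let $M=Y_1\times\cdots\times Y_N$, where each $Y_i$ has $d_i\geqslant N-1$.
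Choose vectors $u_1,\dots,u_N\in\R^{N-1}$, any $N-1$ of which are linearly
independent, and regard $\R^{N-1}$ as a subspace of each $\R^{d_i}$. Apply
Proposition \ref{factor} to $Y_i$, with
\[
 \ell_0=u_i,\qquad
 \mathcal C=\bigcup_{i'\ne i}\operatorname{span}\{u_j:\ j\ne i,i'\}.
\]
Call the resulting data $W_i$, $S_i$, $a^i$, $\beta^i$. There are again three
parameters, chosen in this order: $L$ large, $\nu$ small, and $\delta<\nu$
small.

\subsection{A homogeneous Hamiltonian}

Let $f$ be a smooth convex function with $f(s)=s$ for $s\geqslant4$ and
\[
 f'=\delta\ \text{ on }(-\infty,0],\qquad f'=\nu\ \text{ on }[1,3].
\]
We take its restriction to $[1,\infty)$ to be independent of $\delta$. Fix a
smooth nondecreasing $f_1$ which equals $0$ for $s\leqslant4$ and $s$ for
$s\geqslant5$, and put $f_2=f-f_1$. Define
\[
 F_1:=\sum_if_1(S_i),\qquad F_2:=\sum_if_2(S_i),\qquad
 \Sigma:=\{F_1=L\}\subset T^*M .
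\]
By Proposition \ref{factor}(1), $\Sigma$ is compact, and $\Eu F_1-L$ is bounded
on it independently of $L$. So for large $L$, every ray in $T^*M$ meets
$\Sigma$ exactly once, and transversally. Let $\varrho$ be the homogeneous
function which equals $1$ on $\Sigma$, and put
\[
 H(p):=\varrho(p)\,\big(L+F_2(p/\varrho(p))\big).
\]
This is smooth, homogeneous and, for large $L$, positive. On $\Sigma$,
\[
 X_H=X_{F_2}+T\,X_{F_1},\qquad T:=\frac{L+F_2-\Eu F_2}{\Eu F_1}.
\]
Thus the flow preserves $\Sigma$, and on $\Sigma$ it preserves each $S_i$.
Proposition \ref{factor}(1) gives
\begin{equation}\label{T}
 |T-1|+|\dot T|+|\ddot T|\leqslant C/L,
\end{equation}
with $C$ independent of $L$, $\nu$ and $\delta$. Indeed, $f_2$ and $f_2'$ are
uniformly bounded on the ranges of the $S_i$, and no higher derivatives of
$f_2$ occur because the $S_i$ are conserved.

\subsection{Splitting the curvature}

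Fix a trajectory in $\Sigma$, and regard $T$ as a function of time along it.
On fields tangent to $\Sigma$, the operators $D$ of $H$ and of $F_2+T(t)F_1$
agree modulo $X_{F_1}$. Both preserve tangency to $\Sigma$ and the line
$\R X_{F_1}$, which is the kernel of $\omega$ on $\Sigma$. Hence for
{\it every} field $e=(e_1,\dots,e_N)$ tangent to $\Sigma$,
\begin{equation}\label{split}
 Q^H(e)=\sum_iQ_i(e_i),
\end{equation}
where $Q_i$ belongs to the Hamiltonian $f(S_i)+(T(t)-1)f_1(S_i)$ on $T^*Y_i$.
Neither side changes if a multiple of $X_{F_1}$, or equivalently of
$X_\varrho$, is added to $e$.

For $J\subset\{1,\dots,N\}$ with complement $I$, let $\Sigma_J$ be the compact
subset of $\Sigma$ on which $S_j\leqslant1$ for $j\in J$ and $S_i\geqslant1$
for $i\in I$. These sets cover $\Sigma$. We call the factors in $J$
{\it slow}, and those in $I$ {\it fast}.

\subsection{The fast factors}

Let $\chi_1$ be a smooth function which equals $0$ for $s\leqslant2$ and $1$
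for $s\geqslant3$. For $m\in\R^N$, put $m^i=\sum_{j\ne i}m_ju_j$ and
\[
 A_m:=\sum_i\chi_1(S_i)\,a^i_{m^i},\qquad
 B_m:=\sum_i\chi_1(S_i)\,\beta^i_{m^i}.
\]
Let $\widehat Q_i(e_i,m)$ be the extended form built from $Q_i$ and the
$i$-th summands of $A_m$ and $B_m$.

\begin{lemma}\label{fast}
For $L$ large and $\nu$ small, there is a constant $c>0$, independent of
$\delta$, with the following property. At a point of $\Sigma_J$, let
$e=(e_i)_{i\in I}$ be a vertical section and let $m\in\R^J$. If
$dF_1(e+X_{A_m})=0$, then
\[
 \sum_{i\in I}\widehat Q_i(e_i,m)\geqslant c\,(\|e\|^2+|m|^2).
\]
\end{lemma}

{\it Proof}: For large $L$, some index has $5\leqslant S_i\leqslant L$. So $I$
is nonempty, and $m\mapsto m^i$ is injective on $\R^J$ for each $i\in I$.

Consider an index with $S_i\geqslant3$. The pair $(e_i,m^i)$ is admissible. If
$I$ contains a second index, this is because $m^i\in\mathcal C$. If $I=\{i\}$,
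the hypothesis says that $dS_i(\bar e_i)=0$. Now apply Lemma \ref{shear} and
Proposition \ref{factor}(3).
\begin{itemize}
\item If $S_i\geqslant5$, the Hamiltonian is $T(t)S_i$. By \eqref{T} and the
      bound on $\varpi$ and $\dot\varpi$, the form $\widehat Q_i$ is at least
      half the extended form of $S_i$, once $L$ is large.
\item If $4\leqslant S_i\leqslant5$, the same holds by compactness, since all
      correction terms have coefficients of size $C/L$.
\item If $3\leqslant S_i\leqslant4$, then $\widehat Q_i$ is at least $f'^3$
      times the extended form of $S_i$, because $f''\geqslant0$.
\end{itemize}
Fix $L$. All these terms are positive definite. The index with
$5\leqslant S_i\leqslant L$ contributes at least $c_L|m|^2$, where $c_L$ is
independent of $\nu$ and $\delta$.

Finally, if $1\leqslant S_i\leqslant3$, the Hamiltonian is $\nu S_i$ plus a
constant. After rescaling time, $\widehat Q_i$ is $\nu^3$ times a fixed form
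which is positive definite for $m=0$. So
$\widehat Q_i\geqslant c_\nu\|e_i\|^2-C\nu^3|m|^2$. It suffices to choose
$\nu$ with $NC\nu^3\leqslant c_L/4$. \qed

\medskip
We now fix $L$ and $\nu$. All later constants are independent of $\delta$.

\subsection{Winds on the slow factors}

A slow factor may still lack positivity in one direction, the one detected by
$dW_j$. We supply it by a wind along $W_j$ which is controlled by the fast
factors.

\subsubsection{The perturbation}

Let $\chi_2$ be a smooth function which equals $1$ for $s\leqslant\frac32$ and
$0$ for $s\geqslant2$, and put
\[
 \lambda_j(p):=\chi_2\big(S_j(p/\varrho)\big)\,W_j(p).
\]
Let $\tilde A_m$ and $\tilde B_m$ be the functions, homogeneous of degrees $0$
and $-1$, whose restrictions to $\Sigma$ are
\[
 \tilde A_m=A_m,\qquad \tilde B_m=B_m+(\Eu A_m)(X_\varrho A_m).
\]
Let $\Phi$ be the time one flow of the homogeneous Hamiltonian
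$\eps\tilde A_\lambda+\frac12\eps^2\tilde B_\lambda$, and let
$\Lag=d\Phi(\V)$. We take
\[
 \eps^2=\Lambda\delta^3,
\]
where $\Lambda$ is a large constant independent of $\delta$.

Near $\Sigma_J$, we have $\lambda_j=W_j$ for $j\in J$. The functions
$\varrho$, $\tilde A_m$, $\tilde B_m$ and $\lambda_i$, for $i\in I$, depend
there only on the fast factors. So Lemma \ref{wind} applies, with the terms
containing the $\lambda_i$ collected in $v'$. Since $d\varrho$ is nonzero on
the fast vertical vectors, an $O(\eps)$ adjustment of $e$ makes the vectors of
that lemma exactly tangent to $\Sigma$. Thus $\Lag\cap T\Sigma$ is
parametrized by the pairs $(e,w)$ of fast and slow vertical vectors which
satisfy
\begin{equation}\label{constraint}
 d\varrho(e+X_{A_m})=0,\qquad\text{where } m_j:=dW_j(w_j),\ j\in J .
\end{equation}

On $\Sigma$ we have $d\tilde A_m=dA_m-(\Eu A_m)\,d\varrho$, and
\eqref{constraint} says that $d\varrho(e)=X_\varrho A_m$. Hence, modulo
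$X_\varrho$, the vector corresponding to $(e,w)$ has the components
\begin{equation}\label{components}
 \eps\,(e+X_{A_m})+O(\eps^2)\quad\text{(fast)},\qquad
 w_j+\eps^2\zeta_jX_{W_j}\quad\text{(slow)},
\end{equation}
and our choice of $\tilde B_m$ gives
\begin{equation}\label{zeta}
 m\cdot\zeta=dA_m(e)+B_m+O(\eps).
\end{equation}

\subsubsection{The estimate}

Every $1$-jet of $\Lag\cap T\Sigma$ is represented by a section $u$ for which
\[
 w_j=w_j^0+tw_j^1,\qquad e=e^0+te^1+\textstyle\sum_{j\in J}m_j(t)\,\xi_j .
\]
Here $w_j^0$, $w_j^1$ are constant combinations of a local vertical frame on
$T^*Y_j$, and $e^0$, $e^1$ are constant combinations of a local frame of fast
vertical fields tangent to $\Sigma$. The $\xi_j$ are fixed fast vertical
fields which make \eqref{constraint} hold.

The $j$-th slow factor moves along $X_{S_j}$ at the constant rate
$\vt_j=f'(S_j)\in[\delta,\nu]$. Put
\[
 \mu_j:=|w_j^1|+\vt_j|w_j^0|,\qquad \mu:=\sum_j\mu_j,\qquad
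 n:=|e^0|+|e^1|+\sum_j(|w_j^0|+|w_j^1|).
\]
The first three time derivatives of $m$ are bounded by $C\mu$. We use
\eqref{split} to estimate $Q^H(u)$.

By Lemma \ref{shear}(a) and the convexity of $f$, we have
$Q_j\geqslant Q^{\vt_jS_j}$ for $j\in J$. For the Hamiltonian $\vt_jS_j$ and
$1\leqslant k\leqslant3$, we have $|D^kw_j|\leqslant C\mu_j$ and
$|D^kX_{W_j}|\leqslant C\vt_j$. Also $\omega(w_j,X_{W_j})=-m_j$. The definition
of $Q$ therefore gives
\[
 Q_j(w_j+\eps^2\zeta_jX_{W_j})\geqslant
 Q^{\vt_jS_j}(w_j)-\tfrac12\eps^2m_j\dddot\zeta_j-C\eps^2(\mu+\eps n)\,n .
\]

In the terms $m_j\dddot\zeta_j$, and in the fast component of
\eqref{components}, replace $m(t)$ by $m(0)$ and discard the higher order terms
in $\eps$. This costs at most $C\eps^2(\mu+\eps n)n$. By \eqref{zeta}, these
terms then add up to $\eps^2\sum_{i\in I}\widehat Q_i(e_i,m)$. Lemma
\ref{fast} yields
\[
 Q^H(u)\geqslant\sum_{j\in J}Q^{\vt_jS_j}(w_j)
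   +c\,\eps^2\big(|e^0|^2+|e^1|^2+|m|^2\big)-C\eps^2(\mu+\eps n)\,n .
\]

Next, parts (2) and (3) of Proposition \ref{factor}, with time rescaled, give
\[
 Q^{\vt_jS_j}(w_j)\geqslant c\,\vt_j\mu_j^2-C_1\delta^3m_j^2 .
\]
The negative term is needed only where $S_j\leqslant0$, and there
$\vt_j=\delta$. Fix $\Lambda$ so large that $c\,\eps^2|m|^2$ absorbs all these
negative terms. With
\[
 \mathcal N^2:=\sum_j\vt_j\mu_j^2+\eps^2\big(|e^0|^2+|e^1|^2\big),
\]
we have $\mu\leqslant C\delta^{-1/2}\mathcal N$ and
$\eps n\leqslant C\mathcal N$, because $\vt_j\geqslant\delta$ and
$\eps^2=\Lambda\delta^3$. Consequently
\[
 Q^H(u)\geqslant\big(c-C(\delta+\eps)\big)\,\mathcal N^2 .
\]
Finitely many local frames suffice to cover the sets $\Sigma_J$. We have
proved the following.

\begin{proposition}\label{glued}
For sufficiently small $\delta$, the form $Q^H$ is positive definite on
$1$-jets of sections of $d\Phi(\V)\cap T\Sigma$, at every point of $\Sigma$.
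\end{proposition}

%-----------------------------------------------------------------------------

\section{Positive flag curvature on products}\label{s:main}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $N\geqslant2$, and let $Y_1,\dots,Y_N$ be $(N-1)$-connected compact rank
one symmetric spaces. Then $M=Y_1\times\cdots\times Y_N$ admits a strongly
convex Finsler metric, smooth on $TM\setminus0$, all of whose flag curvatures
are positive.
\end{theorem}

{\it Proof}:
\begin{itemize}
\item The hypothesis says that $d_i\geqslant N-1$ for each $i$. So
      \S\ref{s:assemble} provides a smooth positive homogeneous function $H$,
      and a homogeneous symplectic diffeomorphism $\Phi$ of $T^*M\setminus0$.
\item The Euler field lies in $d\Phi(\V)$ and is transverse to the invariant
      hypersurface $\Sigma$, which meets every ray. By Proposition
      \ref{glued}, $Q^H$ is positive definite on $1$-jets of
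      $d\Phi(\V)/\R\Eu$.
\item Equivalently, $Q^{H\circ\Phi}$ is positive definite on $1$-jets of
      $\V/\R\Eu$. By Lemma \ref{criterion}, $H\circ\Phi$ is the dual norm of
      the required metric. \qed
\end{itemize}

\subsection{Consequences}

\begin{corollary}
The following manifolds admit Finsler metrics of positive flag curvature.
\begin{itemize}
\item[(a)] Every product of two spaces taken from the list $S^n$
           $(n\geqslant2)$, $\mathbb CP^n$, $\mathbb HP^n$, $\mathbb OP^2$.
\item[(b)] Every product $S^{n_1}\times\cdots\times S^{n_N}$ with
           $n_1,\dots,n_N\geqslant N\geqslant2$.
\end{itemize}
In particular, each dimension $n\geqslant4$ contains a closed simply connected
example with total Betti number $2^{\lfloor\sqrt n\rfloor}$. Each even
dimension $n\geqslant6$ contains one with Euler characteristic zero.
\end{corollary}

{\it Proof}: Parts (a) and (b) are special cases of Theorem \ref{main}. For
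the Betti numbers, write $n$ as a sum of $N=\lfloor\sqrt n\rfloor$ integers,
each at least $N$. For the Euler characteristic, use $S^3\times S^{n-3}$. \qed

\subsection{Comments}

Some hypothesis on the factors is necessary. The theorems of Bonnet--Myers and
Synge hold in Finsler geometry \cite{BCS00}. They exclude circle factors, and
they exclude $\R P^2\times\R P^2$.

We do not know whether simple connectivity suffices for every $N$. The
stronger hypothesis was used only to choose $u_1,\dots,u_N$, so that a single
fast factor can serve $N-1$ slow ones. The first case which our argument does
not reach is $S^2\times S^2\times S^2$.

Finally, the winds contribute terms which are odd in $p$. We make no claim
about reversible Finsler metrics, and hence none about Riemannian metrics.

%-----------------------------------------------------------------------------

\section{Appendix: Torus averages}

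Here we prove Lemma \ref{generic}. Call a real representation of $\mathbb T$
{\it multiplicity free} if its irreducible summands are pairwise inequivalent.
Every invariant subspace is then a sum of some of these summands. So there are
only finitely many invariant subspaces.

\subsection{The Killing field}

Let $\mathfrak g$ be the Lie algebra of Killing fields, with an invariant inner
product, and let $\mathfrak t$ be the Lie algebra of $\mathbb T$. The identity
component of the isometry group is transitive on unit covectors. So their
images under the momentum map form a single nonzero adjoint orbit. It meets
$\mathfrak t$ in a finite set.

Choose $W_0\in\mathfrak t$ which is orthogonal to no element of that set. Let
$W$ be the sum of $W_0$ and one nonzero vector from each root plane. The root
planes are pairwise inequivalent, so the $\mathbb T$-translates of $W$ span
$\R W_0\oplus\mathfrak t^\perp$. If $\av{W^2}$ vanished at a unit covector,
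its momentum would lie in $\mathfrak t$ and be orthogonal to $W_0$. This has
been excluded.

\subsection{The subspace}

Let $\widehat B_p\subset\Amb$ be the span of the $\mathbb T$-translates of
$B_p$. Then $\av{|b_f|^2}$ vanishes at $p$ exactly when
$f\perp\widehat B_p$. We claim that there is a finite list of subspaces of
$\Amb$, each of dimension at least $d$, such that every $\widehat B_p$
contains a member of the list. A generic $d$-dimensional subspace of $\Amb$
meets the orthogonal complement of each member only in $0$. So the claim
implies the lemma.

For a sphere, $\Amb=\R^{n+1}$ is multiplicity free, and the $\widehat B_p$
themselves form a finite list.

For a projective space, take $\mathbb T$ to fix the diagonal matrices. The
space $\Amb'$ of off-diagonal matrices is multiplicity free. Its weights are
the roots in the complex case, the $\pm\theta_i\pm\theta_j$ with $i<j$ in the
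quaternionic case, and the short roots of $F_4$ in the octonionic case. A
nonzero element of $B_p$ is a multiple of $x-x'$, where $x$ and $x'$ are
antipodal points of the projective line containing the geodesic. If $x-x'$ is
diagonal, then so are its spectral projections $x$ and $x'$, and that line is
a coordinate line. This leaves two cases.
\begin{itemize}
\item The geodesic lies in no coordinate line. Then $B_p$ projects injectively
      to $\Amb'$. Being invariant, $\widehat B_p$ contains its own projection
      to $\Amb'$. This is one of finitely many invariant subspaces, and has
      dimension at least $d$.
\item The geodesic lies in one of the finitely many coordinate lines. Then
      $\widehat B_p$ lies in the corresponding space of traceless Hermitian
      $2\times2$ matrices. That space is multiplicity free, so again there are
      finitely many possibilities.
\end{itemize}
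This proves the claim. \qed

%-----------------------------------------------------------------------------

\end{document}
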